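\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\D}{\partial}
\newcommand{\Sph}{\mathbb{S}^{n-1}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\avg}{avg}

\title{The Optimal Decay Rate of Waves Outside a Star-Shaped Obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider the wave equation outside a smooth obstacle in $\R^n$, $n\ge3$ odd, with Dirichlet
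boundary conditions. Its rate of local decay is governed by the distance $\Gamma$ from the
\emph{scattering resonances} to the real axis. If the obstacle is star-shaped about a point and
lies within distance $\rho$ of that point, then $\Gamma\ge1/\rho$ by a theorem of Ralston (1978).
The ball gives equality for $n=3,5$, but not for $n\ge7$. Hintz and Zworski conjectured that the
ball is the only non-trapping obstacle in the unit ball of $\R^3$ with $\Gamma=1$.
We settle this conjecture and find the best constant in every odd dimension.
Equality in Ralston's bound holds only for balls in dimensions $3$ and $5$, so the conjecture is
true for convex obstacles. On the other hand, for every odd $n$, the infimum of $\Gamma$ over
obstacles in the unit ball which are star-shaped about $x_0$ is exactly $1/(1+|x_0|)$.
Hence Ralston's constant is optimal in all odd dimensions, and the conjecture as stated is false,
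even for strictly star-shaped obstacles. The nearly optimal obstacles are balls with a narrow
conical cavity filled with needles. Both results rest on the exact Dirichlet to Neumann map of the
sphere and on the Wronskian identity for Hankel functions.
\end{abstract}

\section{Introduction}\label{sec:intro}

Consider a wave outside a reflecting, star-shaped body in a space of odd dimension. The energy
near the body leaks to infinity exponentially fast. In this paper we determine the slowest
possible rate of this decay for a body of given size, and the bodies for which it is attained.
\medskip

\noindent{\bf Background:}\ Morawetz \cite{Mor61} proved that local energy decays outside a
star-shaped obstacle, and Lax, Morawetz and Phillips \cite{LMP} showed that the decay is
exponential. The rate is set by the width of a strip below the real axis which is free of
scattering resonances \cite{LP,DZ}. An explicit width was first obtained by Morawetz \cite{Mor72}.
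The best bound is due to Ralston \cite{Ral}, who used the variational formula for the scattering
matrix of Helton and Ralston \cite{HR}. Frequency-dependent bounds are given in \cite{FL}, and
bounds in hyperbolic space in \cite{HZ18}.

Ralston's bound is attained by the ball in dimensions three and five. This leaves two questions.
Is the ball the only extremal obstacle? And what is the best constant in dimensions $n\ge7$, where
waves decay faster outside the ball than the bound predicts? Hintz and Zworski \cite{HZ17} made a
conjecture on the first question, and supported it by computing the first variation of the
resonances at the ball. To our knowledge both questions have remained open.

Our method comes from the work of Shapiro and Weinstein \cite{SW} on a gas bubble in a
compressible liquid. They replace the unbounded fluid by the Neumann to Dirichlet map of the
sphere, whose eigenvalues are rational functions of the frequency. The radiative part of this map
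is computed from a Wronskian identity, and the resonances are located as zeros of a scalar
function. We use the same reduction with an obstacle inside the sphere in place of the bubble.

\subsection{PDEs for waves outside an obstacle}

Throughout, $n\ge3$ is odd. An \emph{obstacle} $\cO\subset\R^n$ is the closure of a non-empty
bounded open set with smooth boundary, such that $\Omega=\R^n\setminus\cO$ is connected. Its outward
unit normal is $\nu$. If $\cO$ is star-shaped about $x_0$, then $(x-x_0)\cdot\nu\ge0$ on $\D\cO$. We
call $\cO$ \emph{strictly} star-shaped if this inequality is strict. The wave equation is
\begin{equation}\label{eq:wave}
\D_t^2u-\Delta u=0\ \ \text{in }\Omega,\qquad u=0\ \ \text{on }\D\cO .
\end{equation}
The \emph{resonances} of $\cO$ are the poles of the meromorphic continuation of the cut-off
resolvent of the Dirichlet Laplacian, $\chi(-\Delta-\lambda^2)^{-1}\chi$, from $\Im\lambda>0$ to
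$\mathbb{C}$. We set
\[
\Gamma(\cO)=\inf\{\,|\Im\lambda|:\ \lambda\text{ is a resonance of }\cO\,\}.
\]
Note that $\Gamma(a\cO)=\Gamma(\cO)/a$ for $a>0$. Ralston's theorem \cite{Ral} states:
\begin{equation}\label{eq:ralston}
\cO\text{ star-shaped about }x_0\ \text{ and }\ \cO\subset\overline{B}(x_0,\rho)
\quad\Longrightarrow\quad \Gamma(\cO)\ge\frac1\rho .
\end{equation}

\noindent{\bf Conjecture} (Hintz and Zworski \cite{HZ17}){\bf.}\
\emph{If $\cO\subset\overline B(0,1)\subset\R^3$ is non-trapping and $\Gamma(\cO)=1$, then
$\cO=\overline B(0,1)$.}
\medskip

\noindent They single out the convex case as being of interest in its own right.

\subsection{Overview of results and discussion}

\begin{enumerate}
\item {\bf The case of equality (Theorem~\ref{thm:equality}):}\ Equality holds in
\eqref{eq:ralston} if and only if $\cO=\overline B(x_0,\rho)$ and $n\in\{3,5\}$. In particular the
conjecture is true for all convex obstacles, and for all obstacles which are star-shaped about the
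origin.

\item {\bf The best constant (Theorem~\ref{thm:best}):}\ In every odd dimension, and for every
$|x_0|<1$,
\[
\inf\bigl\{\Gamma(\cO):\ \cO\subset\overline B(0,1)\text{ is star-shaped about }x_0\bigr\}
=\frac1{1+|x_0|}.
\]
The case $x_0=0$ shows that \eqref{eq:ralston} cannot be improved in any odd dimension. Since the
unit ball has $\Gamma\ge cn^{1/3}$, it is far from extremal when $n$ is large.

\item {\bf Counterexamples (Corollary~\ref{cor:counter}):}\ Taking $x_0\ne0$ and rescaling gives
strictly star-shaped, hence non-trapping, counterexamples to the conjecture. Ralston's bound is
sometimes quoted as $\Gamma\ge2/\diam\cO$, which is what \eqref{eq:ralston} gives when $\cO$ is
symmetric about $x_0$. For general star-shaped obstacles that form is false, and the optimal bound
is $\Gamma\ge1/\diam\cO$.

\item {\bf Time-decay (Theorem~\ref{thm:decay}):}\ Local energy decays like $t^2e^{-2t/\rho}$, with
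explicit constants which depend neither on the shape of the obstacle nor on $n$. This estimate is
a short consequence of Ralston's argument and Lax--Phillips theory. What is new is that its
exponent is optimal in every odd dimension.

\item {\bf The mechanism of slow decay:}\ Here is the heuristic picture behind item 2. Drill a
narrow cone into the unit ball, with vertex $x_0$ and length $L=1+|x_0|$. Fill it with many thin
needles pointing away from $x_0$. The result is still star-shaped, and the needles act as a
potential $A|x-x_0|^{-2}$. A wave in the cone has radial part $J_\mu(\lambda|x-x_0|)$, with $\mu$
large. At the mouth it meets the exterior, where the radiation condition is nearly
$\D_ru=i\lambda u$. Near the first zero $\beta_\mu$ of $J_\mu$ we have
$J_\mu(z)/J_\mu'(z)\approx z-\beta_\mu$. So the matching condition is
$\lambda L-\beta_\mu\approx-i$, in any dimension. Sections~\ref{sec:cavity} and~\ref{sec:needles}
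contain the proof. The replacement of small holes by a potential is a classical idea
\cite{RT,CM}.
\end{enumerate}

\noindent{\bf Some future directions:}\ Our nearly optimal obstacles are far from convex. We do not
know the best constant for convex obstacles when $n\ge7$, nor whether $\Gamma\ge2/\diam\cO$ holds
for all convex obstacles.

\subsection{Notation}
\begin{itemize}
\item $B=B(0,1)$ and $B_2=B(0,2)$ are open balls, and $r=|x|$.
\item $g_l$ is the projection of $g\in L^2(\Sph)$ onto the spherical harmonics of degree $l$.
\item $N=N(l)=l+(n-3)/2$, a non-negative integer.
\end{itemize}

\section{The Scattering Resonance Problem}\label{sec:srp}

\subsection{The Dirichlet to Neumann map of the sphere}

Define
\begin{equation}\label{eq:xi}
\theta_N(t)=\sum_{m=0}^N\frac{(2N-m)!}{2^{N-m}(N-m)!\,m!}\,t^m,\qquad
\xi_N(z)=i^Nz^{-N}\theta_N(-iz)\,e^{iz}.
\end{equation}
Then $\xi_N(z)=i^{N+1}zh_N^{(1)}(z)$, where $h_N^{(1)}$ is the spherical Hankel function. It solves
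$\xi''+(1-N(N+1)z^{-2})\xi=0$, and $\xi_N(z)\sim e^{iz}$ at infinity. For real $z\neq0$ we have
$\overline{\xi_N(z)}=\xi_N(-z)$ and the Wronskian identity
\begin{equation}\label{eq:wronskian}
\Im\bigl(\xi_N'(z)\,\overline{\xi_N(z)}\bigr)=1 .
\end{equation}
A solution of $(\Delta+\lambda^2)u=0$ is \emph{outgoing} if, outside a ball,
\begin{equation}\label{eq:outgoing}
u=r^{-(n-1)/2}\sum_{l\ge0}\xi_N(\lambda r)\,Y_l(x/r),
\end{equation}
where $Y_l$ is a spherical harmonic of degree $l$.

The resonances of $\overline B$ are the zeros $z_{N,1},\dots,z_{N,N}$ of $\xi_N$, for
$N\ge(n-3)/2$. By Olver's asymptotics \cite{Olv} (see also \cite{Tok,Ste}) there is $c>0$ with
\begin{equation}\label{eq:olver}
\Im z_{N,m}\le-cN^{1/3}\qquad\text{for all }1\le m\le N .
\end{equation}
The zero of $\xi_1$ is $-i$, and the index $N=1$ occurs exactly when $n\in\{3,5\}$.

If $\lambda\neq0$ is not a resonance of $\overline B$, each $g\in H^{1/2}(\D B)$ has a unique
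outgoing extension to $r>1$. Its radial derivative at $r=1$ is
$G(\lambda)g=\sum_lG_l(\lambda)g_l$, where
\begin{equation}\label{eq:G}
G_l(\lambda)=-\frac{n-1}2+\frac{\lambda\,\xi_N'(\lambda)}{\xi_N(\lambda)}
=-\frac{n-1}2+i\lambda+\sum_{m=1}^N\frac{z_{N,m}}{\lambda-z_{N,m}} .
\end{equation}
For $n=3$ this is the function $G_l$ of \cite{SW}. We need the following bounds, uniform in $l$.
They are proved in Appendix~\ref{app:hankel}.

\begin{proposition}\label{prop:G}
\begin{enumerate}
\item[(i)] For $k>0$ and $l\ge0$,
\[
\Re G_l(k)\le0<\Im G_l(k),\qquad |G_l(k)-ik|\le C(1+l),
\]
where $C$ depends only on $n$.
\item[(ii)] There is a function $\varepsilon(k)$, tending to $0$ as $k\to\infty$, such that for large
$k$ no $G_l$ has a pole in $|\lambda-k|\le4$, and in this disc
\[
|G_l(\lambda)-G_l(k)|\le\varepsilon(k)\,(k+l)\qquad\text{for all }l\ge0.
\]
\end{enumerate}
\end{proposition}

\subsection{General obstacles}

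We use four classical facts. For (F1)--(F3) see \cite[Chapters III and V]{LP} and
\cite[Chapter 4]{DZ}.

\begin{itemize}
\item[(F1)] All resonances lie in $\Im\lambda<0$. A number $\lambda\ne0$ is a resonance if and only
if there is an outgoing solution $u\not\equiv0$ of $(\Delta+\lambda^2)u=0$ in $\Omega$ with $u=0$ on
$\D\cO$.

\item[(F2)] For real $k\ne0$ and $g\in L^2(\Sph)$ there is a unique solution $e=e(k,g)$ of
$(\Delta+k^2)e=0$ in $\Omega$, with $e=0$ on $\D\cO$, which for large $r$ has the form
\begin{equation}\label{eq:e}
e=r^{-(n-1)/2}\sum_{l\ge0}\bigl[\xi_N(-kr)\,g_l+\xi_N(kr)\,(S(k)g)_l\bigr].
\end{equation}
As an element of $C^\infty(\overline\Omega)$, it depends smoothly on $k$ and continuously on $g$.
The scattering matrix $S(k)$ is unitary and extends holomorphically to a neighborhood of
$\Im\lambda\ge0$, where it is Fredholm of index zero. A point $\lambda$ with $\Im\lambda<0$ is a
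resonance if and only if $S(\bar\lambda)$ is not injective. If $\cO\subset\overline B(0,R)$, then
$\Theta_R(\lambda)=e^{2iR\lambda}S(\lambda)$ satisfies $\|\Theta_R(\lambda)\|\le1$ for
$\Im\lambda\ge0$.

\item[(F3)] Let $\cO\subset B(0,R)$, and let $H^2$ be the Hardy space of $L^2(\Sph)$-valued functions
in the upper half plane. Let $Z_R(t)$ be the compression of multiplication by $e^{it\lambda}$ to
$H^2\ominus\Theta_RH^2$ (the Lax--Phillips semigroup). If a solution of \eqref{eq:wave} has initial
data supported in $B(0,R)$, then its energy in $B(0,R)$ at time $t\geq 0$ is at most $\|Z_R(t)\|^2$
times its initial energy.

\item[(F4)] A star-shaped obstacle is non-trapping, and a non-trapping obstacle has only finitely
many resonances in each strip $\Im\lambda\ge-\gamma$; see \cite{MS,Vai} and
\cite[Section 4.6]{DZ}.
\end{itemize}

\section{A Dilation Identity}\label{sec:dilation}

This section reproduces the argument of \cite{HR,Ral}, in a form which keeps track of strict
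inequality.

\begin{proposition}\label{prop:dilation}
For real $k\ne0$, $g\in L^2(\Sph)$ and $e=e(k,g)$,
\begin{equation}\label{eq:dilation}
2ik^2\,\langle S'(k)g,S(k)g\rangle=\int_{\D\cO}(x\cdot\nu)\,|\D_\nu e|^2\,dS .
\end{equation}
\end{proposition}

\begin{proof}
By continuity we may assume that $g$ is a finite sum of spherical harmonics. The function
$f=x\cdot\nabla e-k\D_ke+\frac{n-1}2e$ solves $(\Delta+k^2)f=0$, and $f=(x\cdot\nu)\D_\nu e$ on
$\D\cO$. The operator $r\D_r-k\D_k$ annihilates functions of $kr$. So for large $r$,
\[
f=-k\,r^{-(n-1)/2}\sum_l\xi_N(kr)\,(S'(k)g)_l .
\]
By Green's formula, the right side of \eqref{eq:dilation} equals
$\int_{|x|=R}(f\,\D_r\bar e-\bar e\,\D_rf)\,dS$ for large $R$. The terms $\xi_N(-kr)g_l$ of $e$
contribute nothing to this integral. By \eqref{eq:wronskian} the other terms contribute
$(-k)(-2ik)\langle S'(k)g,S(k)g\rangle$.
\end{proof}

\begin{proposition}\label{prop:julia}
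Let $\cO\subset\overline B$ be star-shaped about $0$, and let $\Theta=\Theta_1$.
\begin{enumerate}
\item[(i)] If $k\in\R\setminus\{0\}$ and $0<y\le1$, then $\Theta(k+iy)$ is injective.
\item[(ii)] If $k\in\R$ and $0\le y<1$, then $\Theta(k+iy)$ is invertible and
$\|\Theta(k+iy)^{-1}\|\le\frac{1+y}{1-y}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $k\ne0$ and $\|g\|=1$, and set $\varphi(\lambda)=\langle\Theta(\lambda)g,\Theta(k)g\rangle$. Then
$|\varphi|\le1$ in the upper half plane and $\varphi(k)=1$. By \eqref{eq:dilation},
\[
\varphi'(k)=id,\qquad d=2-\frac1{2k^2}\int_{\D\cO}(x\cdot\nu)|\D_\nu e|^2\,dS .
\]
We claim that $d<2$. The non-negative function $x\cdot\nu$ has integral $n|\cO|>0$, so it is
positive on an open subset of $\D\cO$. If $\D_\nu e$ vanished there, then $e\equiv0$ by unique
continuation, and hence $g=0$.

Suppose that $\varphi$ is not constant. Then $d>0$ by Hopf's lemma. The function
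$F=i(1+\varphi)/(1-\varphi)$ has positive imaginary part in the upper half plane, and
$F(\lambda)\sim-2/(d(\lambda-k))$ as $\lambda\to k$. By the Herglotz representation,
$y\Im F(k+iy)$ is non-decreasing in $y>0$. Therefore, at $\lambda=k+iy$,
\[
\frac{1+|\varphi|}{1-|\varphi|}\ \ge\ \Im F\ \ge\ \frac2{d\,y}\ >\ \frac1y .
\]
This gives
\[
\|\Theta(k+iy)g\|\ge|\varphi(k+iy)|>\frac{1-y}{1+y}\qquad(y>0),
\]
which also holds if $\varphi$ is constant. Part (i) follows. Part (ii) follows as well, by
continuity when $k=0$, since $\Theta$ has index zero.
\end{proof}

\section{Statements of Detailed Results}\label{sec:statements}

\begin{theorem}[The case of equality]\label{thm:equality}
Let $\cO\subset\overline B(x_0,\rho)$ be star-shaped about $x_0$. Then $\Gamma(\cO)>1/\rho$, unless
$\cO=\overline B(x_0,\rho)$ and $n\in\{3,5\}$. In those cases $\Gamma(\cO)=1/\rho$.
\end{theorem}

\begin{corollary}[Convex obstacles]\label{cor:convex}
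If $\cO\subset\overline B$ is convex, then $\Gamma(\cO)\ge1$. Equality holds if and only if
$\cO=\overline B$ and $n\in\{3,5\}$.
\end{corollary}

\begin{proof}
Let $x_0$ be the point of $\cO$ nearest to the origin. By convexity $|x-x_0|\le|x|\le1$ for all
$x\in\cO$, so Theorem~\ref{thm:equality} applies with $\rho=1$. In the case of equality,
$\overline B(x_0,1)=\cO\subset\overline B$ forces $x_0=0$.
\end{proof}

\begin{theorem}[The best constant]\label{thm:best}
Let $x_0\in B$ and $\delta>0$. There is an obstacle $\cO\subset B$, strictly star-shaped about $x_0$,
such that
\[
\frac1{1+|x_0|}\ \le\ \Gamma(\cO)\ <\ \frac1{1+|x_0|}+\delta .
\]
The first inequality holds for every obstacle in $\overline B$ which is star-shaped about $x_0$.
\end{theorem}

\begin{corollary}\label{cor:counter}
In every odd dimension $n\ge3$:
\begin{enumerate}
\item[(i)] The constant $1$ in \eqref{eq:ralston} is optimal.
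\item[(ii)] The infimum of $\Gamma(\cO)\diam\cO$ over star-shaped obstacles is $1$.
\item[(iii)] For each $R>1/2$ there is a strictly star-shaped obstacle in $B(0,R)$ with $\Gamma=1$.
In particular, the conjecture of Hintz and Zworski is false.
\end{enumerate}
\end{corollary}

\begin{proof}
For (i), take $x_0=0$ in Theorem~\ref{thm:best}. Taking $|x_0|$ close to $1$ gives obstacles
$\cO\subset B$ with $\Gamma(\cO)$ arbitrarily close to $1/2$. Together with \eqref{eq:ralston} for
$\rho=\diam\cO$, this proves (ii). For (iii), use the dilated obstacle $a\cO$ with $a=\Gamma(\cO)$.
\end{proof}

Let $E_R(t)=\int_{\Omega\cap B(x_0,R)}(|\D_tu|^2+|\nabla u|^2)\,dx$ denote the local energy.

\begin{theorem}[Time-decay]\label{thm:decay}
Let $\cO\subset\overline B(x_0,\rho)$ be star-shaped about $x_0$, and let $R>\rho$.
\begin{enumerate}
\item[(i)] Every finite energy solution of \eqref{eq:wave} with data supported in $B(x_0,R)$ satisfies
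\[
E_R(t)\le(2\tau-1)^2e^{2-2\tau}E_R(0)\qquad\text{when}\quad\tau:=\frac{t-2(R-\rho)}\rho\ge1 .
\]
\item[(ii)] For each $\gamma>1/\rho$ there is such an obstacle for which no estimate of the form
$E_R(t)\le Ce^{-2\gamma t}E_R(0)$ holds.
\end{enumerate}
\end{theorem}

Theorem~\ref{thm:equality} is proved in Section~\ref{sec:equality}, Theorem~\ref{thm:best} in
Sections~\ref{sec:cavity} and~\ref{sec:needles}, and Theorem~\ref{thm:decay} in
Section~\ref{sec:decay}.

\section{Purely imaginary resonances; Proof of Theorem~\ref{thm:equality}}\label{sec:equality}

Proposition~\ref{prop:julia} gives no strict inequality on the imaginary axis. There we compare
the outgoing Dirichlet to Neumann map with that of the interior of the ball. The result is a
strict form of a comparison theorem of Lax and Phillips \cite{LP69}, and it does not require $\cO$
to be star-shaped.

\begin{proposition}\label{prop:imag}
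Let $\cO\subset\overline B$ have a resonance $-i\sigma$ with $0<\sigma\le1$. Then $\cO=\overline B$,
$\sigma=1$ and $n\in\{3,5\}$.
\end{proposition}

\begin{proof}
Set $p_N(t)=t^{-N}e^t\theta_N(-t)=(-1)^N\xi_N(-it)$ and $\iota_N(t)=t^{1/2}I_{N+1/2}(t)>0$. Both solve
$p''=(1+N(N+1)t^{-2})p$. As $t\to0$ they behave like positive multiples of $t^{-N}$ and $t^{N+1}$.
Hence their Wronskian is a negative constant:
\begin{equation}\label{eq:wr2}
p_N'\iota_N-p_N\iota_N'=-c_N<0 .
\end{equation}
The ratio of the coefficients of $t^{m+1}$ and $t^m$ in $\theta_N$ is
$2(N-m)/((2N-m)(m+1))$. It equals $1$ for $m=0$ and is smaller for $m\ge1$. Grouping the terms of
$\theta_N(-\sigma)$ in pairs, we find
\begin{equation}\label{eq:pos}
p_N(\sigma)\ge0,\quad\text{with equality only if }N=1\text{ and }\sigma=1 .
\end{equation}

Let $u\not\equiv0$ be an outgoing solution as in (F1), extended by zero to $\cO$. For $r\ge1$ write
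$u=r^{-(n-1)/2}\sum_lp_N(\sigma r)Y_l$. Let $Q(v)=\int_B(|\nabla v|^2+\sigma^2|v|^2)$. Apply Green's
formula in $\Omega\cap B(0,R)$ and let $R\downarrow1$. This gives
\[
Q(u)=\sum_l\Bigl(\sigma p_Np_N'-\frac{n-1}2p_N^2\Bigr)\|Y_l\|^2,
\]
where the functions are evaluated at $\sigma$. Let $U$ solve $(\Delta-\sigma^2)U=0$ in $B$, with $U=u$
on $\D B$. Then
\[
Q(U)=\sum_l\Bigl(\sigma\frac{\iota_N'}{\iota_N}-\frac{n-1}2\Bigr)p_N^2\,\|Y_l\|^2 .
\]
Since $u-U\in H^1_0(B)$, we have $Q(u-U)=Q(u)-Q(U)$. By \eqref{eq:wr2},
\[
0\le Q(u-U)=-\sigma\sum_lc_N\frac{p_N(\sigma)}{\iota_N(\sigma)}\,\|Y_l\|^2 .
\]
By \eqref{eq:pos}, it follows that $u=U$ in $B$, and that $p_N(\sigma)Y_l=0$ for every $l$. Thus $u$
vanishes on $\D B$, so $U=0$, and so $u=0$ in $B$. As $u$ is analytic and not identically zero in
the connected set $\Omega$, the open set $B\cap\Omega$ is empty. Therefore $\cO=\overline B$. Finally,
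some $Y_l$ is non-zero, and \eqref{eq:pos} gives $N(l)=1$ and $\sigma=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:equality}]
We may assume $x_0=0$ and $\rho=1$. Let $\lambda$ be a resonance with $\Im\lambda\ge-1$. By (F2) and
Proposition~\ref{prop:julia}(i), $\Re\lambda=0$. By Proposition~\ref{prop:imag}, $\cO=\overline B$,
$\lambda=-i$ and $n\in\{3,5\}$. In these cases $-i$ is indeed a resonance, so $\Gamma=1$. In all other
cases every resonance has $\Im\lambda<-1$, and then $\Gamma>1$ by (F4).
\end{proof}

\section{Resonances of a conical cavity}\label{sec:cavity}

In this section the needles are replaced by a potential. We show that the resulting model has a
resonance with imaginary part close to $-1/L$, where $L=1+|x_0|$. Constants may depend on $n$ and
$L$, and $o(\cdot)$ refers to the limit $\mu\to\infty$ of a parameter $\mu$.

\subsection{The model problem}

Rotate so that $x_0=-be_n$, with $b=L-1\in[0,1)$. Use polar coordinates $x=x_0+s\omega$ about $x_0$,
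and let $\vartheta$ be the angle between $\omega$ and $e_n$. The sphere $\D B$ is the graph
$s=s_B(\omega)=b\cos\vartheta+(1-b^2\sin^2\vartheta)^{1/2}$. Set
\[
w=\mu^{-3/4},\qquad\Sigma=\{\omega:\vartheta<w\},\qquad s_1=L-2w^2 .
\]
Over $\overline\Sigma$, the sphere $\D B$ and its surface measure satisfy
\begin{equation}\label{eq:geom}
s_1+\tfrac12w^2\le s_B\le L,\qquad dS=L^{n-1}(1+O(w^2))\,d\omega .
\end{equation}
The cavity is $\cC=\{\omega\in\Sigma,\ 0<s<s_B(\omega)\}$. We divide it into the sector
$\cC_1=\cC\cap\{s<s_1\}$ and the thin layer $\cC_2=\cC\setminus\cC_1$.

Let $\kappa_1<\kappa_2$ be the first two Dirichlet eigenvalues of the cap $\Sigma$. Let $\chi$ be the
real first eigenfunction, with $\|\chi\|_{L^2(\Sigma)}=1$, extended by zero. The numbers $w^2\kappa_1$
and $w^2\kappa_2$ converge to the first two Dirichlet eigenvalues of the unit ball in $\R^{n-1}$, which
are distinct. Define
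\[
A=\mu^2-\kappa_1-(n/2-1)^2,\qquad V=As^{-2}\,\mathbf 1_{\cC_1},\qquad k=\beta_\mu/s_1 .
\]
Here $\beta_\mu=\mu+O(\mu^{1/3})$ is the first positive zero of $J_\mu$ \cite{Olv}. For large $\mu$ we
have $A>0$ and
\begin{equation}\label{eq:scales}
w\asymp k^{-3/4},\qquad\kappa_1\asymp\kappa_2\asymp k^{3/2},\qquad
(A+\kappa_1)s_1^{-2}=k^2+O(k^{4/3}).
\end{equation}

Let $X=\{u\in H^1(B):u=0\text{ a.e.\ outside }\cC\}$. For $|\lambda-k|\le2$ consider the symmetric
\emph{bilinear} form
\[
a_\lambda(u,v)=\int_B\bigl(\nabla u\cdot\nabla v+(V-\lambda^2)uv\bigr)\,dx
-\int_{\D B}(G(\lambda)u)\,v\,dS .
\]
It is bounded on $X$, by Hardy's inequality and Proposition~\ref{prop:G}, and holomorphic in
$\lambda$.

\begin{proposition}\label{prop:model}
For all large $\mu$ there are $\lambda_0=k-i/L+o(1)$ and $u_0\in X\setminus\{0\}$ such that
$a_{\lambda_0}(u_0,v)=0$ for all $v\in X$.
\end{proposition}

We prove this by reducing the problem to a scalar equation on the disc
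$D=\{|\lambda-k+i/L|\le1/4\}$. All estimates below are uniform for $\lambda\in D$. Introduce
\[
X_0=\Bigl\{q\in X:\ \int_\Sigma q(s,\omega)\chi(\omega)\,d\omega=0\text{ for }0<s\le s_1\Bigr\},
\qquad \|q\|_*^2=\|\nabla q\|_{L^2(B)}^2+k\|q\|_{L^2(\D B)}^2 .
\]
Elements of $X$ vanish on a fixed open subset of $B$. So the trace and Poincar\'e inequalities in
$B$ give
\begin{equation}\label{eq:trace}
\sum_l(1+l)\|q_l\|^2\le C\|\nabla q\|_{L^2(B)}^2,
\end{equation}
where $q_l$ refers to the trace on $\D B$. Integration in $s$ across $\cC_2$, whose thickness is at
most $2w^2$, gives
\begin{equation}\label{eq:layer}
\|q(s_B(\cdot),\cdot)-q(s_1,\cdot)\|_{L^2(\Sigma)}\le Cw\|q\|_*,\qquad
\|q\|_{L^2(\cC_2)}\le Cwk^{-1/2}\|q\|_* .
\end{equation}

The approximate solution is
\[
\phi_\lambda=\begin{cases}y_\lambda(s)\chi(\omega)&\text{in }\cC_1,\\ \chi(\omega)&\text{in }\cC_2,\end{cases}
\qquad y_\lambda(s)=\Bigl(\frac s{s_1}\Bigr)^{1-n/2}\frac{J_\mu(\lambda s)}{J_\mu(\lambda s_1)} .
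\]
The zeros of $J_\mu$ are real, so $\phi_\lambda\in X$ is defined and holomorphic for $\lambda$ near
$D$. By the choice of $A$, it solves $(-\Delta+V-\lambda^2)\phi_\lambda=0$ in $\cC_1$.

\begin{lemma}\label{lem:coercive}
There is $c>0$ such that, for large $\mu$, $\Re[(1+i)\,a_\lambda(q,\bar q)]\ge c\|q\|_*^2$ for all
$q\in X_0$.
\end{lemma}

\begin{lemma}\label{lem:residual}
\begin{enumerate}
\item[(i)] $|a_\lambda(\phi_\lambda,q)|\le o(k^{1/2})\|q\|_*$ for all $q\in X_0$.
\item[(ii)] With $\zeta=\lambda-k$, we have
$a_\lambda(\phi_\lambda,\phi_\lambda)=kL^{n-1}\bigl(\frac1{L\zeta}-i\bigr)+o(k)$.
\end{enumerate}
\end{lemma}

\subsection{Proof of Proposition~\ref{prop:model}}

By Lemma~\ref{lem:coercive} and the Lax--Milgram theorem there is a unique $q_\lambda\in X_0$ with
$a_\lambda(\phi_\lambda+q_\lambda,q)=0$ for all $q\in X_0$. It is holomorphic in $\lambda$, and
$\|q_\lambda\|_*=o(k^{1/2})$ by Lemma~\ref{lem:residual}(i). Set
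$F(\lambda)=a_\lambda(\phi_\lambda+q_\lambda,\phi_\lambda)$. By Lemma~\ref{lem:residual} and the symmetry of
$a_\lambda$,
\[
\frac{F(k+\zeta)}{kL^{n-1}}\ \longrightarrow\ \frac1{L\zeta}-i
\qquad\text{uniformly for }|\zeta+i/L|\le1/4 .
\]
The limit has a simple zero at $\zeta=-i/L$. By Rouch\'e's theorem, $F$ has a zero
$\lambda_0=k-i/L+o(1)$.

Let $u_0=\phi_{\lambda_0}+q_{\lambda_0}$. It is non-zero because $\phi_{\lambda_0}\notin X_0$. Every
$v\in X$ is the sum of a multiple of $\phi_{\lambda_0}$, an element of $X_0$, and a function
$f(s)\chi(\omega)\in X$ with $f(s)=0$ for $s\ge s_1$. By construction $a_{\lambda_0}(u_0,\cdot)$ vanishes on
the first two. On the third, $a_{\lambda_0}(\phi_{\lambda_0},f\chi)=0$ by the equation for
$\phi_{\lambda_0}$, and $a_{\lambda_0}(q_{\lambda_0},f\chi)=0$ by orthogonality to $\chi$. \qed

\subsection{Proofs of Lemmas~\ref{lem:coercive} and~\ref{lem:residual}}

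\begin{proof}[Proof of Lemma~\ref{lem:coercive}]
We estimate three contributions, using $\Re[(1+i)\lambda^2]=k^2+O(k)$.
\smallskip

\noindent{\bf The sector.} For $s<s_1$, the function $q(s,\cdot)\in H_0^1(\Sigma)$ is orthogonal to
$\chi$. Choose $c_1\in(0,1/2)$, independent of $\mu$, with $1-\kappa_1/\kappa_2\ge2c_1$. Then
\[
\int_\Sigma|\nabla_\omega q|^2\ \ge\ c_1\int_\Sigma|\nabla_\omega q|^2+(\kappa_1+c_1\kappa_2)\int_\Sigma|q|^2 .
\]
By \eqref{eq:scales}, for $s<s_1$ and large $\mu$,
\[
(A+\kappa_1+c_1\kappa_2)s^{-2}-\Re[(1+i)\lambda^2]\ \ge\ c_1\kappa_2s_1^{-2}-Ck^{4/3}\ \ge\ 0 .
\]
So $\cC_1$ contributes at least $c_1\|\nabla q\|_{L^2(\cC_1)}^2$.
\smallskip

\noindent{\bf The layer.} By \eqref{eq:layer}, $\cC_2$ contributes at least
$\|\nabla q\|_{L^2(\cC_2)}^2-Ckw^2\|q\|_*^2$, and $kw^2\to0$.
\smallskip

\noindent{\bf The sphere.} This contribution is $\sum_l(\Im G_l(\lambda)-\Re G_l(\lambda))\|q_l\|^2$. By
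Proposition~\ref{prop:G}(i), for any $c_2\in(0,1)$,
\[
\Im G_l(k)-\Re G_l(k)\ \ge\ c_2\Im G_l(k)\ \ge\ c_2\bigl(k-C(1+l)\bigr).
\]
By Proposition~\ref{prop:G}(ii) and \eqref{eq:trace}, the contribution is therefore at least
\[
c_2k\|q\|_{L^2(\D B)}^2-Cc_2\|\nabla q\|_{L^2(B)}^2-C\varepsilon(k)\|q\|_*^2 .
\]
Fix $c_2$ with $Cc_2\le c_1/2$ and add the three estimates.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:residual}]
Write $\phi=\phi_\lambda$. From \eqref{eq:geom} and $\kappa_1\asymp w^{-2}$ we have
\[
\|\phi\|_{L^2(\cC_2)}\le Cw,\quad\|\nabla\phi\|_{L^2(\cC_2)}\le C,\quad
\int_{\D B}\phi^2\,dS=L^{n-1}+o(1),\quad\|\phi\|_{H^1(\D B)}\le C/w .
\]
By interpolation, $\sum_l(1+l)\|\phi_l\|^2\le C/w$. Proposition~\ref{prop:G} gives
$|G_l(\lambda)-ik|\le C(1+l)+\varepsilon(k)k$. Hence, for $v\in X$,
\begin{equation}\label{eq:Gerr}
\Bigl|\int_{\D B}\bigl((G(\lambda)-ik)\phi\bigr)v\,dS\Bigr|
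\le Cw^{-1/2}\Bigl(\sum_l(1+l)\|v_l\|^2\Bigr)^{1/2}+C\varepsilon(k)\,k\,\|v\|_{L^2(\D B)} .
\end{equation}

\noindent{\bf Part (i):} The integral over $\cC_1$ vanishes by orthogonality to $\chi$. By
\eqref{eq:layer}, the integral over $\cC_2$ is at most $C(1+k^{3/2}w^2)\|q\|_*\le C\|q\|_*$. With $v=q$,
the right side of \eqref{eq:Gerr} is at most $C(k^{3/8}+\varepsilon(k)k^{1/2})\|q\|_*$. It remains to
bound $k\int_{\D B}\phi q\,dS$. Since $\int_\Sigma\chi\,q(s_1,\cdot)\,d\omega=0$, \eqref{eq:geom} and
\eqref{eq:layer} give
\[
k\Bigl|\int_{\D B}\phi\,q\,dS\Bigr|\le Ckw\|q\|_*\le Ck^{1/4}\|q\|_* .
\]

\noindent{\bf Part (ii):} The integral over $\cC_2$ is $O(1+k^2w^2)=o(k)$. By \eqref{eq:Gerr} with
$v=\phi$, the boundary term is $-ikL^{n-1}+o(k)$. Integrating by parts, the integral over $\cC_1$ is
\[
s_1^{n-1}y_\lambda'(s_1)=s_1^{n-1}\lambda\,\frac{J_\mu'(\beta_\mu+s_1\zeta)}{J_\mu(\beta_\mu+s_1\zeta)}+O(1).
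\]
The function $Y(t)=J_\mu(\beta_\mu+t)/J_\mu'(\beta_\mu)$ solves
\[
Y''+\frac{Y'}{\beta_\mu+t}+\Bigl(1-\frac{\mu^2}{(\beta_\mu+t)^2}\Bigr)Y=0,\qquad Y(0)=0,\quad Y'(0)=1 .
\]
Both coefficients tend to zero locally uniformly in $t\in\mathbb{C}$. So $Y(t)\to t$ and $Y'(t)\to1$
locally uniformly. Since $|\zeta|\ge1/4$ for $\lambda\in D$, the integral over $\cC_1$ equals
$kL^{n-1}/(L\zeta)+o(k)$.
\end{proof}

\section{From the potential to needles; Proof of Theorem~\ref{thm:best}}\label{sec:needles}

Now \emph{fix} a large $\mu$, and let $\lambda_0$, $u_0$ be as in Proposition~\ref{prop:model}. Constants
may now depend on $\mu$. We construct star-shaped obstacles $\cO_j$ with resonances converging to
$\lambda_0$. The cross-sections of the needles are given by the next lemma. It is the construction
of Cioranescu and Murat \cite{CM}, carried out on the sphere; see Appendix~\ref{app:holes}.

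\begin{lemma}\label{lem:holes}
For large $j$ there are a closed set $E_j\subset\Sph$, an open set $E_j'\supset E_j$, and a Lipschitz
function $W_j:\Sph\to[0,1]$ vanishing on $E_j'$, with the following properties. The sequence $W_j$
converges to $1$ weakly in $H^1(\Sph)$. For every $g\in H^1(\Sph)$ which vanishes a.e.\ on $E_j$,
\begin{equation}\label{eq:strange}
\Bigl|\int_{\Sph}\nabla W_j\cdot\nabla g\,d\omega-A\int_{\Sph}g\,d\omega\Bigr|
\le Cj^{-1/2}\|\nabla g\|_{L^2(\Sph)} .
\end{equation}
\end{lemma}

\subsection{The obstacles}

Let $K=\overline B\setminus\{s>0,\ \omega\in\Sigma\}$ be the drilled ball, which has Lipschitz boundary.
Add the needles:
\[
K_j=K\cup\{0<s\le s_1,\ \omega\in E_j\cap\Sigma\}.
\]
The set $K_j$ is compact and star-shaped about $x_0$, so its radial function is upper
semicontinuous. That function is therefore a decreasing limit of smooth positive functions on
$\Sph$. These define strictly star-shaped obstacles which decrease to $K_j$. By compactness, one of
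them, $\cO_j$, satisfies
\begin{equation}\label{eq:Oj}
K_j\subset\cO_j\subset\{\dist(x,K)<1/j\}\ \cup\ \{0<s<s_1+1/j,\ \omega\in E_j'\cap\Sigma\},
\end{equation}
since the set on the right is an open neighborhood of $K_j$.

For $M=K$ or $M=\cO_j$, let $\cH(M)=\{u\in H^1(B_2):u=0\text{ a.e.\ on }M\}$. Smooth functions which
vanish near $M$ are dense in $\cH(M)$. For $|\lambda-k|<2$ put
\[
b_\lambda(u,v)=\int_{B_2}(\nabla u\cdot\nabla v-\lambda^2uv)\,dx-\frac12\int_{\D B_2}(G(2\lambda)u)\,v\,dS,
\qquad b^V_\lambda(u,v)=b_\lambda(u,v)+\int_{B_2}Vuv\,dx .
\]
Here $\frac12G(2\lambda)$ is the outgoing Dirichlet to Neumann map of $\D B_2$. By
Proposition~\ref{prop:G}, $\Re G_l(2\lambda)\le\varepsilon(2k)(2k+l)$. As $\mu$ is large, the trace
inequality gives G\aa rding's inequality
\begin{equation}\label{eq:garding}
\Re b_\lambda(u,\bar u)\ge\tfrac12\|u\|_{H^1(B_2)}^2-C\|u\|_{L^2(B_2)}^2 .
\end{equation}
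So $b_\lambda$ on $\cH(\cO_j)$, and $b_\lambda^V$ on $\cH(K)$, define holomorphic Fredholm families of index
zero. By (F1), the first has a kernel exactly at the resonances of $\cO_j$.

The second has a kernel at $\lambda_0$, namely $u_0$ continued as an outgoing solution outside $B$.
It has no kernel when $\Im\lambda>0$. Indeed, an element of the kernel would then extend to an $L^2$
eigenfunction of a self-adjoint operator, with the non-real eigenvalue $\lambda^2$. By the analytic
Fredholm theorem, $\lambda_0$ is an isolated point of the set where $b^V_\lambda$ has a kernel.

\begin{lemma}\label{lem:limit}
Suppose that, along a subsequence, $\lambda_j\to\lambda$ with $|\lambda-k|<2$, that $f_j\to f$ in
$L^2(B_2)$, and that $u_j\in\cH(\cO_j)$ is bounded in $L^2(B_2)$ and satisfies
\[
b_{\lambda_j}(u_j,v)=\int_{B_2}f_jv\,dx\qquad\text{for all }v\in\cH(\cO_j).
\]
Then a further subsequence of $u_j$ converges in $L^2(B_2)$ to a function $u\in\cH(K)$, and
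$b_\lambda^V(u,v)=\int_{B_2}fv\,dx$ for all $v\in\cH(K)$.
\end{lemma}

\begin{proof}
By \eqref{eq:garding}, $u_j$ is bounded in $H^1(B_2)$. So we may assume that $u_j\to u\in\cH(K)$
weakly in $H^1$ and strongly in $L^2$.

Let $v$ be smooth and vanish near $K$, and let $0<h<w^2/2$. Choose a smooth function
$\eta(s)\in[0,1]$ which equals $1$ for $s\le s_1+h/3$ and $0$ for $s\ge s_1+2h/3$. By \eqref{eq:geom},
$\psi=v\,\eta(s)\mathbf 1_\Sigma(\omega)$ belongs to $C_c^\infty(\cC)$. Define
\[
v_j=v-(1-W_j(\omega))\,\psi .
\]
By \eqref{eq:Oj}, $v_j\in\cH(\cO_j)$ for large $j$. Moreover $v_j=v$ near $\D B_2$, and $v_j\to v$ and
$(1-W_j)\nabla\psi\to0$ in $L^2$. Testing the equation with $v_j$ therefore gives
\begin{equation}\label{eq:test}
b_\lambda(u,v)+\lim_{j\to\infty}\int_{\cC}\psi\,\nabla u_j\cdot\nabla W_j\,dx=\int_{B_2}fv\,dx .
\end{equation}
By the Cauchy--Schwarz inequality, the part of the middle integral where $s>s_1$ is at most
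$Ch^{1/2}$, with $C$ independent of $j$ and $h$. The part where $s<s_1$ equals
\[
\int_0^{s_1}s^{n-3}\int_{\Sph}\Bigl(\nabla_\omega(\psi u_j)\cdot\nabla_\omega W_j
-u_j\,\nabla_\omega\psi\cdot\nabla_\omega W_j\Bigr)\,d\omega\,ds .
\]
The second term tends to zero, since $u_j$ converges strongly and $\nabla W_j\rightharpoonup0$. For
a.e.\ $s<s_1$, the function $(\psi u_j)(s,\cdot)$ vanishes on $E_j$. So, by \eqref{eq:strange}, the
first term tends to
\[
A\int_0^{s_1}s^{n-3}\int_\Sigma uv\,d\omega\,ds=\int_{B_2}Vuv\,dx .
\]
Let $h\to0$ in \eqref{eq:test}, and use the density of the functions $v$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:best}}

The lower bound is \eqref{eq:ralston} with $\rho=L$. For the upper bound, choose $\mu$ so large that
$|\Im\lambda_0|<1/L+\delta/2$.
\medskip

\noindent{\bf Claim:} \emph{The obstacles $\cO_j$ have resonances which converge to $\lambda_0$.}
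\medskip

Suppose not. Then there is a small closed disc $D_0$ centered at $\lambda_0$ which contains no
resonance of $\cO_j$ for infinitely many $j$, and such that $b_\lambda^V$ has no kernel for
$\lambda\in\D D_0$. For these $j$ and for $\lambda\in D_0$, let $u_j(\lambda)\in\cH(\cO_j)$ solve
\[
b_\lambda(u_j(\lambda),v)=\int_{B_2}\overline{u_0}\,v\,dx\qquad\text{for all }v\in\cH(\cO_j).
\]
It is holomorphic in $\lambda$. The norms $\|u_j(\lambda)\|_{L^2}$ are bounded on $\D D_0$, uniformly in
$j$. Otherwise we could normalize an unbounded sequence and apply Lemma~\ref{lem:limit} with $f=0$,
obtaining a kernel of $b^V_\lambda$ at some $\lambda\in\D D_0$.

By the maximum principle, $u_j(\lambda_0)$ is bounded in $L^2$. Lemma~\ref{lem:limit} now gives
$u\in\cH(K)$ with $b_{\lambda_0}^V(u,v)=\int\overline{u_0}\,v$ for all $v\in\cH(K)$. Take $v=u_0$. Since
$b^V_{\lambda_0}$ is symmetric, the left side is zero, while the right side is $\|u_0\|_{L^2}^2>0$. This
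contradiction proves the claim.

For large $j$ we have $\cO_j\subset B(0,1+1/j)$, by \eqref{eq:Oj}. As $x_0\in B$, there are factors
$t_j\to1$ such that $x_0+t_j(\cO_j-x_0)\subset B$. These obstacles are strictly star-shaped about
$x_0$, and their resonances are those of $\cO_j$ divided by $t_j$. For large $j$ they satisfy
$\Gamma<1/L+\delta$. \qed

\section{Time-decay estimates; Proof of Theorem~\ref{thm:decay}}\label{sec:decay}

We may assume $x_0=0$ and $\rho=1$.
\medskip

\noindent{\bf Part (i):} Since $\Theta_R=e^{2i(R-1)\lambda}\Theta_1$, Proposition~\ref{prop:julia}(ii) gives
\[
\|\Theta_R(\lambda)^{-1}\|\le\frac{1+y}{1-y}\,e^{2(R-1)y}\qquad\text{for }0\le\Im\lambda\le y<1 .
\]
Let $P_-$ be the orthogonal projection of $L^2$ onto $(H^2)^\perp$, the Hardy space of the lower half
plane. The projection of $H^2$ onto $H^2\ominus\Theta_RH^2$ is $\Theta_RP_-\Theta_R^{-1}$. Hence
$\|Z_R(t)f\|=\|P_-\Theta_R^{-1}e^{it\lambda}f\|$. For $h\in(H^2)^\perp$,
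\[
\langle\Theta_R^{-1}e^{it\lambda}f,h\rangle_{L^2}
=\int_\R e^{it\lambda}\,\bigl\langle\Theta_R(\lambda)^{-1}f(\lambda),\,h(\bar\lambda)\bigr\rangle\,d\lambda .
\]
The integrand is holomorphic in $0<\Im\lambda<1$. Moving the contour to $\Im\lambda=y$ and using the
Cauchy--Schwarz inequality, we obtain
\[
\|Z_R(t)\|\le\frac{1+y}{1-y}\,e^{-y\tau}.
\]
Choose $y=1-1/\tau$ and apply (F3).
\medskip

\noindent{\bf Part (ii):} The resolvent is the Laplace transform in time of the solution with data
$(0,f)$, and local energy controls the local $L^2$ norm by Poincar\'e's inequality. So the stated
estimate would continue the resolvent, cut off to $B(0,R)$, holomorphically to
$\Im\lambda>-\gamma$. This is impossible for the obstacle of Theorem~\ref{thm:best} with $x_0=0$ and
$\delta=\gamma-1$. \qed

\appendix

\section{Hankel Functions; Proof of Proposition~\ref{prop:G}}\label{app:hankel}

\noindent{\bf Part (i):} For $k>0$ we have \cite[Section 10.49]{DLMF}
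\[
M(k):=|\xi_N(k)|^2=\sum_{m=0}^N\frac{(2m)!}{4^m(m!)^2}\,\frac{(N+m)!}{(N-m)!}\,k^{-2m}.
\]
By \eqref{eq:wronskian} and \eqref{eq:G},
\[
G_l(k)=-\frac{n-1}2+\frac{kM'(k)}{2M(k)}+\frac{ik}{M(k)} .
\]
The coefficients of $M$ are positive and the first is $1$. Hence $M\ge1$ and $-N\le kM'/(2M)\le0$.
This gives the signs and the bound on the real part. The coefficient of $k^{-2m}$ is at most
$(N+1)^{2m}$. If $N+1\le k/2$, it follows that
\[
0\le k-\Im G_l(k)\le k(M-1)\le\tfrac43(N+1)^2/k\le N+1 .
\]
If $N+1>k/2$, then $0\le k-\Im G_l(k)\le k<2(N+1)$.
\medskip

\noindent{\bf Part (ii):} Take imaginary parts in the second formula of \eqref{eq:G}. Since
$\Im G_l(k)>0$, we get
\[
\sum_{m=1}^N\frac{|\Im z_{N,m}|}{|k-z_{N,m}|^2}<1 .
\]
By \eqref{eq:olver}, $\sum_m|k-z_{N,m}|^{-2}\le CN^{-1/3}$ for all $k>0$ and $N\geq 1$. For each fixed $N$
this sum tends to zero as $k\to\infty$. Therefore
\[
\alpha(k):=\sup_N\sum_{m=1}^N|k-z_{N,m}|^{-2}\ \longrightarrow\ 0\qquad\text{as }k\to\infty .
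\]
In particular $|k-z_{N,m}|\ge\alpha(k)^{-1/2}\ge8$ for large $k$. If $|\lambda-k|\le4$, then
$|\lambda-z_{N,m}|\ge\frac12|k-z_{N,m}|$. Using $|z_{N,m}|\le k+|k-z_{N,m}|$, we conclude that
\[
|G_l(\lambda)-G_l(k)|=|\lambda-k|\,\Bigl|\,i-\sum_m\frac{z_{N,m}}{(\lambda-z_{N,m})(k-z_{N,m})}\Bigr|
\le4+8k\,\alpha(k)+8N\alpha(k)^{1/2}.
\]
The right side is at most $\varepsilon(k)(k+l)$ with $\varepsilon(k)\to0$. \qed

\section{Perforations of the sphere; Proof of Lemma~\ref{lem:holes}}\label{app:holes}

Let $d=n-1\ge2$ and $\epsilon=1/j$, and write $D(p,t)$ for a geodesic disc in $\Sph$. Take a maximal
$\epsilon$-separated set $\{p_i\}$, with Voronoi cells $T_i$. The discs $D_i=D(p_i,\epsilon/2)$ are
disjoint, and $D_i\subset T_i\subset\overline D(p_i,\epsilon)$. The larger discs have bounded overlap.

Since $d\ge2$, the capacity of $\overline D(p_i,t)$ relative to $D_i$ increases continuously from $0$ to
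$\infty$ as $t$ goes from $0$ to $\epsilon/2$. Choose $t_i$ so that it equals $A|T_i|$, and let
$E_j=\bigcup_i\overline D(p_i,t_i)$. Let $U_j$ be the continuous function which is $0$ on $E_j$, is $1$
outside $\bigcup_iD_i$, and is harmonic elsewhere. In each $D_i$ it is radial, with flux $A|T_i|$
through every level set. Hence
\begin{equation}\label{eq:coarea}
\int_{\{U_j<a\}}|\nabla U_j|^2\,d\omega=a\,A\,|\Sph|\qquad(0<a\le1).
\end{equation}
By Poincar\'e's inequality in each $D_i$, $\|1-U_j\|_{L^2}\le C\epsilon$.

If $g\in H^1(\Sph)$ vanishes on $E_j$, Green's formula gives
\[
\int_{\Sph}\nabla U_j\cdot\nabla g\,d\omega=A\sum_i|T_i|\,\avg_{\D D_i}g .
\]
The scaled trace and Poincar\'e inequalities in $D(p_i,\epsilon)$ give
\[
\bigl|\avg_{\D D_i}g-\avg_{T_i}g\bigr|\le C\epsilon^{1-d/2}\|\nabla g\|_{L^2(D(p_i,\epsilon))}.
\]
There are $O(\epsilon^{-d})$ cells, each of measure $O(\epsilon^d)$. Summing over $i$ with the
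Cauchy--Schwarz inequality, we obtain
\[
\Bigl|\int_{\Sph}\nabla U_j\cdot\nabla g\,d\omega-A\int_{\Sph}g\,d\omega\Bigr|\le C\epsilon\|\nabla g\|_{L^2}.
\]
Finally set $E_j'=\{U_j<\epsilon\}$ and $W_j=\max(U_j-\epsilon,0)$. By \eqref{eq:coarea}, $W_j$ is bounded in
$H^1$ and $\|\nabla(U_j-W_j)\|_{L^2}^2=\epsilon A|\Sph|$. Also $W_j\to1$ in $L^2$. This proves the weak
convergence and \eqref{eq:strange}. \qed

\end{document}
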